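\documentclass[reqno]{amsart}
\usepackage{fullpage,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\K}{{\mathbb K}}
\newcommand{\Proj}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title[Okamoto's space and surfaces of positive index]{Okamoto's space and the geometric Bombieri--Lang conjecture\\ for surfaces of positive index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the algebraic points of a surface of general type over the function field of a curve in characteristic zero. We prove that if $c_1^2>2c_2$, then outside finitely many rational and elliptic curves the height of a point is bounded linearly by its discriminant. The geometric Bombieri--Lang conjecture follows for these surfaces: their rational points are not Zariski dense unless the surface is birationally isotrivial. Points of large height solve an ordinary differential equation of order two. The proof constructs a space of initial values for this equation, shows that the solutions keep away from its infinity set, and determines the shape which this forces on that set.
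\end{abstract}

\maketitle

\section{Introduction}
Let $k$ be an algebraically closed field of characteristic zero, and let $K_0=k(B)$ be the function field of a smooth projective curve. This paper is about the inequality
\begin{equation}
h(P)\le c\,(d(P)+1)
\label{main}
\end{equation}
between the height and the discriminant of the algebraic points $P$ of a surface $X$ of general type over $K_0$. Vojta's conjecture predicts that it holds outside a proper closed subset of $X$. It implies the geometric Bombieri--Lang conjecture \cite{lang86}, according to which $X(K_0)$ is not Zariski dense unless $X$ is birationally isotrivial.

For curves, the conjecture is the theorem of Manin \cite{manin} and Grauert \cite{grauert}, and Vojta \cite{vojta} proved a precise form of (\ref{main}). Grauert's method shows that the points of large height satisfy a differential equation. Noguchi \cite{noguchi81} extended it to varieties with ample cotangent bundle, for which Moriwaki \cite{moriwaki} obtained (\ref{main}). The conjecture is also known for subvarieties of abelian varieties, by Buium \cite{buium92} and Hrushovski \cite{hrushovski}, and for hyperbolic families which are hyperbolically embedded along their degenerate fibres \cite{noguchi85}. Mourougane \cite{mourougane} treated sufficiently variable hypersurfaces of large degree, and Xie and Yuan \cite{xy1,xy2} treated large classes of varieties which are finite over abelian varieties.

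For a constant surface, a condition on the Chern numbers is enough. Bogomolov \cite{bog77} bounded the curves of given genus when $c_1^2>c_2$. Miyaoka \cite{miyaoka} showed that the cotangent bundle is ample outside a proper closed subset when the index $(c_1^2-2c_2)/3$ is positive. The corresponding theorems for entire curves are due to Lu and Yau \cite{luyau} for positive index, and to McQuillan \cite{mcq98} for $c_1^2>c_2$.

However, these arguments do not carry over to a surface which varies with the point of $B$. The differential equation then depends on that point, and no longer defines a foliation on a surface. The other results above do not cover positive index either, since such a surface can be simply connected and contain rational curves \cite{ru}. To our knowledge, the conjecture has remained open for this class. \emph{We prove that, for every surface of general type over $K_0$ with $c_1^2>2c_2$, the inequality (\ref{main}) holds outside finitely many curves of geometric genus at most one.} This is Theorem \ref{mainthm}, and the geometric Bombieri--Lang conjecture for these surfaces is Corollary \ref{blcor}. We do not prove the conjecture for all surfaces; see Remark \ref{scoperem}.

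The approach comes from the work of Duistermaat and Joshi \cite{dj} on the first Painlev\'e equation. Following Okamoto \cite{okamoto}, they blow up a compactified phase space until the time-dependent vector field has no base points. They show that the set where the field is infinite repels the solutions, and deduce that the limit set of a solution lies in its complement. We apply this plan to the equation satisfied by points of large height. The limit is now taken as the height tends to infinity, and the limit set is replaced by a nef class which has intersection number zero with the infinity set. For the Painlev\'e equation, the infinity set is a degenerate elliptic fibre. We show that no such possibility is left on a surface of general type.

\subsection{Outline of the paper}
In \S\ref{eqsec}, we derive the differential equation, by a version of Miyaoka's computation with one more variable. In \S\ref{okasec}, we describe its infinity set $I$ on a suitable model. The blow-ups which produce this model are carried out in Appendix \ref{app}. We show in \S\ref{repelsec} that the solutions meet $I$ only a negligible number of times, and conclude that the intersection form on $I$ is negative semidefinite. In \S\ref{semisec}, we rule this out on a surface of general type. The main theorem is deduced in \S\ref{finalsec}.

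\subsection{Notation}\label{notation}
Let $\K$ be an algebraic closure of $K_0$. We fix $z\in K_0\setminus k$, and a dot denotes the derivation $d/dz$ of $\K$, whose field of constants is $k$. Varieties and points are taken over $\K$. A \emph{model} of a surface is a smooth projective surface with the same function field.

For a point $P$, let $B_P\to B$ be the covering with function field $K_0(P)$. Let $n_P$ be its degree, and $e_v$ its ramification index at $v\in B_P$. We put
\[
d(P)=\frac1{n_P}\sum_v(e_v-1),\qquad h_M(P)=\frac1{n_P}\deg\sigma_P^*{\mathcal M}.
\]
Here ${\mathcal M}$ extends the line bundle $M$ to a projective family over $B$, and $\sigma_P$ is the map of $B_P$ to that family. The height $h_M$ is defined up to a bounded function. We write $h$ for the height of an ample line bundle, normalized so that $h\ge1$.

A height $h_M$ is bounded below outside the zeros of any nonzero section of $M$. Hence, outside a proper closed subset, $h_M=O(h)$ for every $M$, and $h=O(h_M)+O(1)$ if $M$ is big. We replace $K_0$ by a finite extension whenever this is needed to define finitely many objects. This multiplies heights by a constant and increases $d+1$ by at most a constant factor.

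\section{The differential equation for points of large height}
\label{eqsec}
In this section, we show that a failure of (\ref{main}) on a surface of positive index produces a differential equation on another surface, with many solutions of large height.

\begin{definition}
An \emph{escaping family} on an irreducible projective variety $X$ is an ultrafilter on $X(\K)$ which contains the complement of every proper closed subset, and along which $(d(P)+1)/h(P)\to0$. A property holds for \emph{almost all} $P$ if it holds on a set of the ultrafilter.
\end{definition}

If (\ref{main}) fails for every $c$ outside every proper closed subset $Z$, then the sets $\{P\notin Z\mid h(P)>c(d(P)+1)\}$ form a filter base, so that an escaping family exists. By \S\ref{notation}, an escaping family on one model of a surface is an escaping family on every model.

Let $X$ be a smooth projective surface. The sheaf $\cE=\Omega^1_{X/k}$ is locally free of rank three, and with $\Omega=\Omega^1_{X/\K}$ there is an exact sequence
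\begin{equation}
0\to\cO_X\,dz\to\cE\to\Omega\to0.
\label{ext}
\end{equation}
Let $\pi:Y\to X$ be the bundle of rank one quotients of $\cE$, and let $\xi=\cO_Y(1)$. The section $dz$ of $\xi$ vanishes on the divisor $H=\Proj(\Omega)$. A point $P$ determines the quotient $dg\mapsto \frac{d}{dz}(g(P))$ of the fibre of $\cE$. This is a point $jP\in Y\setminus H$, defined over $K_0(P)$.

\begin{lemma}\label{tautlem}
We have $h_\xi(jP)\le d(P)+O(1)$.
\end{lemma}
\begin{proof}
Extend $X$ to a smooth projective threefold ${\mathcal X}\to B$. The image of $\sigma_P^*\Omega^1_{\mathcal X}\to\Omega^1_{B_P}$ is a line bundle whose degree is $n_Ph_\xi(jP)$, if we compute the height on $\Proj(\Omega^1_{\mathcal X})$. This degree is at most $\deg\Omega^1_{B_P}=n_P(d(P)+\deg\Omega^1_B)$.
\end{proof}

For a minimal surface of general type, $\Omega$ and its symmetric powers are semistable with respect to $K_X$ \cite{bog78,enoki}. We use this in the following form, for a line bundle $M$:
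\begin{equation}
\operatorname{Hom}(M,S^m\Omega)\ne0\quad\Longrightarrow\quad M\cdot K_X\le\tfrac m2\,K_X^2.
\label{semistable}
\end{equation}

\begin{lemma}\label{biglem}
Let $X$ be minimal of general type, with $c_1^2>2c_2$. Then $\xi$ is big on $Y$, and on every prime divisor $W\ne H$ of $Y$ which dominates $X$.
\end{lemma}
\begin{proof}
By Serre duality, $H^2(X,S^i\Omega)$ is dual to $\operatorname{Hom}((i-1)K_X,S^i\Omega)$, which vanishes for $i\ge3$ by (\ref{semistable}). By (\ref{ext}), $S^n\cE$ has a filtration with quotients $S^i\Omega$, $0\le i\le n$. Hence $h^2(X,S^n\cE)$ is bounded in $n$. The Chern classes of $\cE$ are those of $\Omega$, so that
\[
\xi^4=c_1^2-c_2>0,\qquad \xi^3\cdot\pi^*M=K_X\cdot M.
\]
The Riemann--Roch theorem gives $h^0(Y,n\xi)\ge\xi^4\,n^4/24-O(n^3)$. Thus $\xi$ is big.

Write $W\sim m\xi-\pi^*M$ with $m\ge1$. The equation of $W$ is a map $M\to S^m\cE$. Its image in $S^m\Omega$ is not zero, because $W\ne H$. Therefore (\ref{semistable}) yields
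\begin{equation}
\xi^3\cdot W=m\,(c_1^2-c_2)-K_X\cdot M\ge\tfrac m2\,(c_1^2-2c_2)>0.
\label{xi3}
\end{equation}
For $n\ge m$, the sheaf $\pi_*\cO_W(n\xi)$ is the cokernel of $S^{n-m}\cE\otimes M\to S^n\cE$, and the higher direct images vanish. Hence $h^2(W,n\xi)\le h^2(X,S^n\cE)$ is bounded, and $h^0(W,n\xi)\ge(\xi^3\cdot W)\,n^3/6-O(n^2)$.
\end{proof}

\begin{definition}
A \emph{system} on a surface is a derivation $\partial$ of its function field which extends $d/dz$. A point $P$ of a model is a \emph{solution} if $\partial$ preserves the local ring at $P$ and $(\partial g)(P)=\frac d{dz}(g(P))$ for every $g$ in that ring.
\end{definition}

In local coordinates, a system is a pair of first order differential equations in $z$, and the solutions just defined are its algebraic solutions.

\begin{corollary}\label{odecor}
Suppose that a surface $X$ as in Lemma \ref{biglem} has an escaping family. Then there is a system on a surface of general type which has an escaping family of solutions.
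\end{corollary}
\begin{proof}
Let $W\subset Y$ be the smallest closed set which contains $jP$ for almost all $P$. Then $W$ is irreducible, dominates $X$ and is not contained in $H$. Almost all $jP$ avoid any given proper closed subset of $W$.

If $\xi$ were big on $W$, then $n\xi-\pi^*A$ would have a nonzero section on $W$ for some $n>0$ and some ample $A$. Lemma \ref{tautlem} would give $h(P)=O(d(P)+1)$ for almost all $P$, which is false. By Lemma \ref{biglem}, $W$ is therefore a surface. It is generically finite over $X$, and hence of general type. The points $jP$ form an escaping family on it, since $d(jP)=d(P)$.

On $Y\setminus H$, the quotient of the sections $dg$ and $dz$ of $\xi$ defines a derivation $\K(X)\to\K(W)$. It extends uniquely to a derivation $\partial$ of $\K(W)$. For $g$ regular at $P$, we have $(\partial g)(jP)=\frac d{dz}(g(P))$ by the definition of $jP$. Wherever $W\to X$ is \'etale, this identity extends to the local ring of $W$. So almost all $jP$ are solutions.
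\end{proof}

\section{The infinity set in Okamoto's space}
\label{okasec}
From here to the end of \S\ref{semisec}, $\partial$ is an arbitrary system and $X$ denotes a model of its surface. In this section, we describe $\partial$ near the curves on which it is infinite.

If $x,y$ are local coordinates at a point, then
\begin{equation}
\partial g=\partial_zg+g_x\,\partial x+g_y\,\partial y,
\label{chain}
\end{equation}
where $\partial_z$ is the extension of $d/dz$ which kills $x$ and $y$. The local ring is preserved by $\partial_z$ and by the two partial derivatives. The \emph{infinity set} $I$ is the union of the finitely many curves along which $\partial x$ or $\partial y$ has a pole. Outside $I$, the local rings are preserved by $\partial$.

For a curve $C=\{y=0\}$, let $\delta=\delta(C)\ge0$ be the least integer for which
\begin{equation}
\partial x=y^{-\delta}a,\qquad\partial y=y^{1-\delta}b
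\label{smooth}
\end{equation}
with $a$ and $b$ regular at the general point of $C$. We call $C$ \emph{tangential} if $\delta\ge1$ and $a|_C\ne0$, and \emph{transversal} if $\delta\ge2$ and $a|_C=0$. By (\ref{chain}), these notions do not depend on the coordinates. The tangential and transversal curves are exactly the components of $I$, and every other curve has $\delta\le1$. We put
\[
D=\sum_{C\subset I}\delta(C)\,C.
\]

Suppose that $I$ has simple normal crossings. At a smooth point of $I$, (\ref{smooth}) holds with $a$ and $b$ regular. We write $a_0$, $a_1$ and $b_0$ for the values of $a$, $a_x$ and $b$ at the point. A singular point of $I$ is called a \emph{corner}. At a corner, $D$ has an equation $x^{\delta_1}y^{\delta}=0$, and
\begin{equation}
\partial x/x=x^{-\delta_1}y^{-\delta}\alpha,\qquad\partial y/y=x^{-\delta_1}y^{-\delta}\beta,
\label{corner}
\end{equation}
with $\alpha$ and $\beta$ regular.

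\begin{definition}
The model $X$ is \emph{reduced} if $I$ has simple normal crossings and
\begin{itemize}
\item[i)] at every corner, $\alpha$ and $\beta$ do not both vanish;
\item[ii)] at every smooth point of $I$, either $a_0\ne0$, or $a_1\ne n\,b_0$ for all integers $n\ge1$.
\end{itemize}
A smooth point of $I$ which lies on a tangential curve and has $a_0=0$ is called a \emph{base point}.
\end{definition}

On a transversal curve, condition ii) says that $b_0\ne0$. For the first Painlev\'e equation, the surface of \cite{dj} has no base points. In general they cannot all be removed, but they behave in a simple way under blowing up.

\begin{lemma}\label{reslem}
Every system has a reduced model. If a base point of a reduced model is blown up, then the new model is reduced, and the exceptional curve is tangential and contains exactly one base point.
\end{lemma}

The proof is given in Appendix \ref{app}. From now on all models are reduced.

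Let $C=\{y=0\}$ be tangential, and let $e$ be a local equation of $D$. By (\ref{chain}), $e\,\partial$ induces a vector field on $C$. These fields form a nonzero section of $T_C\otimes\cO(D)|_C$, whose zeros are the corners and the base points on $C$. We call them the \emph{zeros of $C$}, and write $\kappa(C)$ for their number, counted with multiplicity. The \emph{index} of $C$ at a point $p$ is the residue at $p$ of
\[
\theta_y=\left.\frac{\partial y/y}{\partial x}\right|_C\,dx,
\]
where $x,y$ are coordinates at $p$. It vanishes if $p$ is not a zero. Part iii) below is the formula of Camacho and Sad \cite{cs}, in a time-dependent setting.

\begin{lemma}\label{formlem}
\begin{itemize}
\item[i)] If $C$ is transversal, then $D\cdot C=0$.
\item[ii)] If $C$ is tangential of genus $g$, then $D\cdot C=2g-2+\kappa(C)$.
\item[iii)] If $C$ is tangential, then the sum of its indices is $C^2$.
\item[iv)] Let $C$ and $C_1$ meet at a corner. If $C_1$ is transversal, then $C$ is tangential and has a simple zero of index $0$ there. If $C$ is tangential and has a simple zero of index $\lambda\ne0$ there, then $C_1$ is tangential and has a simple zero of index $1/\lambda$.
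\end{itemize}
\end{lemma}
\begin{proof}
If $C=\{y=0\}$ is transversal, then $e\,\partial u$ vanishes on $C$ for every regular function $u$. Hence the restrictions of $e\,\partial y/y$ to $C$ do not depend on $y$, and form a section of $\cO(D)|_C$. This section has no zeros: at a smooth point of $I$ we have $b_0\ne0$, and at a corner $\alpha$ vanishes on $C$, so that $\beta\ne0$. This proves i). Statement ii) is the degree of $T_C\otimes\cO(D)|_C$.

If $C$ is tangential, then (\ref{chain}) gives $(\partial u/\partial x)|_C=d(u|_C)/dx$ for every $u$ which is regular along $C$. Therefore $\theta_y$ does not depend on $x$, and $\theta_{uy}=\theta_y+d\log(u|_C)$ if $u$ is a unit along $C$. Take a rational function $y$ with divisor $C+R$, where $C$ is not a component of $R$. The residue of $\theta_y$ at $p$ is the index at $p$ plus the local intersection number of $R$ and $C$. The residue theorem and $R\cdot C=-C^2$ give iii).

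In (\ref{corner}), let $C=\{y=0\}$ and $C_1=\{x=0\}$. The curve $C$ is tangential with a simple zero if and only if $\alpha(0)\ne0$, and its index is then $\beta(0)/\alpha(0)$. The same holds for $C_1$, with $\alpha$ and $\beta$ exchanged. If $C_1$ is transversal, then $\beta(0)=0$, so that $\alpha(0)\ne0$. This proves iv).
\end{proof}

\section{The solutions near the infinity set}
\label{repelsec}
In this section, we assume that $\partial$ has an escaping family of solutions. We show that these solutions keep away from $I$, in the sense that the height relative to any component of $I$ is negligible compared with $h$. The first lemma says that, away from the base points, a solution can reach $I$ only by branching.

\begin{lemma}\label{keylem}
If a component $C$ of $I$ contains no base point, then $h_C(P)\le d(P)+O(1)$ for all solutions $P$ outside a proper closed subset.
\end{lemma}
\begin{proof}
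Near each point of $C$ there is a rational function $g$ such that $g/\partial g$ is a local equation of $D$. There are three cases.
\begin{itemize}
\item[a)] At a smooth point of $I$ with $C$ tangential, we take $g=1+x$, which is a unit.
\item[b)] At a smooth point of $I$ with $C$ transversal, we take $g=y$.
\item[c)] At a corner, we take $g=x$ or $g=y$, according as $\alpha$ or $\beta$ is a unit.
\end{itemize}
Choose finitely many such pairs $(U_i,g_i)$, with the $U_i$ Zariski open, so that those of types a) and b) cover $C$ minus its corners, and those of type c) cover the corners. Extend $X$ to a projective family over $B$. All these properties continue to hold for the closures of $C$ and $D$ over the complement of a finite set $\Sigma\subset B$. We include the zeros and poles of $dz$ in $\Sigma$.

Let $P\notin I$ be a solution which lies in all the $U_i$, and put $\gamma_i=g_i(P)$. Then $\gamma_i/\dot\gamma_i$ is the value of $g_i/\partial g_i$ at $P$. Since $d\gamma_i/\gamma_i$ has at most simple poles on $B_P$,
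\begin{equation}
\ord_v(\gamma_i/\dot\gamma_i)\le\ord_v(dz)+1.
\label{logder}
\end{equation}
The term $+1$ can be omitted if $\gamma_i$ is a unit at $v$. Let $m_v$ and $m_v^*$ be the intersection multiplicities of $\sigma_P$ at $v$ with the closures of $C$ and of $D$.

Suppose that $v$ is not over $\Sigma$ and that $m_v>0$. Then $\ord_v(dz)=e_v-1$. If $\sigma_P(v)$ is not a corner, we use a chart of type a) or b) which contains it, and otherwise one of type c). In each case $m_v^*=\ord_v(\gamma_i/\dot\gamma_i)$. In case a), (\ref{logder}) gives $m_v\le m_v^*\le e_v-1$. In cases b) and c) we have $m_v^*\ge m_v+1$, because $\delta\ge2$ or because a second curve passes through the point. So $m_v\le e_v-1$ again.

Over each point of $\Sigma$, the $v$-adic points of $X$ are covered by bounded subsets of the $U_i$ and of $X\setminus C$, independently of $P$; see \cite[Ch.~10, \S1]{lang83}. As $g_i/\partial g_i$ lies in the ideal of $C$ on $U_i$, we get either $m_v=O(e_v)$ or $m_v\le\ord_v(\gamma_i/\dot\gamma_i)+O(e_v)$ for some $i$. By (\ref{logder}), $m_v=O(e_v)$ in both cases. Summation over $v$ proves the lemma.
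\end{proof}

For a divisor $M$ on any model, let $\tau(M)$ be the limit of $h_M(P)/h(P)$ along the escaping family. Here $h$ is an ample height on one fixed model. The function $\tau$ is finite and additive. It is compatible with pull-back, non-negative on effective divisors and positive on big ones. If $M$ is numerically trivial and $A$ is ample, then $A+nM$ is ample for all integers $n$, so that $\tau(M)=0$. Thus $\tau(M)=\tau_X\cdot M$ for a nonzero nef real class $\tau_X$ on each model $X$. We call $\tau$ the \emph{limit class} of the family.

The treatment of the base points in the next proof, by blowing up indefinitely, is an idea of McQuillan \cite{mcq98}.

\begin{lemma}\label{zerolem}
We have $\tau(C)=0$ for every component $C$ of $I$.
\end{lemma}
\begin{proof}
If $C$ contains no base point, this follows from Lemma \ref{keylem}. Otherwise, blow up the base points on $C$. The strict transform of $C$ meets the exceptional curves at corners, and so it contains no base point. Hence $\tau(C)$ is the sum of the numbers $\tau(E_1)$, where $E_1$ runs over the exceptional curves.

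Fix one such $E_1$, and put $\epsilon=\tau(E_1)$. By Lemma \ref{reslem}, we can define $E_{n+1}$ as the exceptional curve of the blow-up of the unique base point on $E_n$. The strict transform of $E_n$ then has no base point, so that $\tau(E_{n+1})=\tau(E_n)=\epsilon$. Let $X_n$ be obtained from $X$ by the $n$ blow-ups which produce $E_1,\dots,E_n$. The total transforms of these curves are mutually orthogonal and orthogonal to the classes from $X$, and each has square $-1$. Therefore
\[
0\le\tau_{X_n}^2=\tau_X^2-n\,\epsilon^2
\]
for every $n$. It follows that $\epsilon=0$.
\end{proof}

\begin{corollary}\label{semicor}
If a system has an escaping family of solutions, then the intersection matrix of the components of $I$ is negative semidefinite.
\end{corollary}
\begin{proof}
The components are orthogonal to the nonzero nef class $\tau_X$. Apply the Hodge index theorem.
\end{proof}

\begin{remark}
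Eremenko \cite{eremenko} proved that the rational solutions of a first order algebraic differential equation over ${\mathbb C}(z)$ have bounded degree. This fails in order two, as $w=z^n$ solves $(z\dot w/w)^{\bullet}=0$. Corollary \ref{semicor} restores it for every irreducible second order equation whose infinity set is not negative semidefinite. Indeed, the rational solutions then have bounded height outside a curve, and those on the curve satisfy a fixed first order equation.
\end{remark}

\section{Semidefinite infinity sets on surfaces of general type}
\label{semisec}
In this section, we prove that a system on a surface of general type has no escaping family of solutions. We use the following standard fact. A connected configuration of curves with negative semidefinite intersection matrix is either negative definite or of \emph{fibre type}. In the second case, the kernel of the matrix is spanned by a divisor $F=\sum n_CC$ with all $n_C>0$. This divisor is nef, and every proper subconfiguration is negative definite.

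\subsection{Definite and tangential configurations}
\begin{lemma}\label{deflem}
If $X$ is of general type and $I$ is empty or negative definite, then there is no escaping family of solutions.
\end{lemma}
\begin{proof}
Choose $m$ such that $|mK_X|$ defines a birational map, and let $V$ be the space of rational $m$-canonical forms which are regular outside $I$. The polar divisor $Z$ of such a form satisfies $Z\cdot(mK_X+Z)\ge0$. As $I$ is negative definite, this leaves only finitely many possibilities for $Z$. So $V$ has a finite basis $s_0,\dots,s_N$.

The Lie derivative along $\partial$ takes $\phi\,(dx\wedge dy)^m$ to
\[
\bigl(\partial\phi+m\,\phi\,((\partial x)_x+(\partial y)_y)\bigr)\,(dx\wedge dy)^m.
\]
It preserves $V$, and so it takes $s_i$ to $\sum_j a_{ij}s_j$ with $a_{ij}\in\K$. If $P$ is a solution outside a proper closed subset, then the vector $u$ with entries $(s_i/s_0)(P)$ satisfies $\dot u=(a-\mu)u$ for some scalar $\mu\in\K$. Thus $\K u$ is a rank one submodule of a fixed differential module.

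Such submodules fall into finitely many isomorphism classes, by the Jordan--H\"older theorem. After rescaling $u$, we may therefore take $\mu$ from a fixed finite set. For each $\mu$, the solutions $u\in\K^{N+1}$ form a finite-dimensional vector space over $k$. Hence the points $[u]\in\Proj^N(\K)$ have bounded height. Since $X$ is mapped birationally to its image, $h(P)$ is bounded outside a proper closed subset.
\end{proof}

\begin{lemma}\label{tanlem}
If a connected component of $I$ is of fibre type and all its curves are tangential, then $K_X\cdot F\le0$. In particular, $X$ is not of general type.
\end{lemma}
\begin{proof}
Every corner on a curve $C$ is a zero of $C$. Lemma \ref{formlem} ii) and the adjunction formula give $D\cdot C\ge(K_X+I)\cdot C$. Multiply by $n_C$ and sum. As $F\cdot D=F\cdot I=0$, we get $K_X\cdot F\le0$. On the other hand, a big divisor has positive intersection number with every nonzero nef class.
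\end{proof}

For the first Painlev\'e equation, $F$ is the fibre of type ${\rm II}^*$ found in \cite{dj}, and equality holds in this lemma.

\subsection{Configurations with a transversal curve}
The chains in the next lemma are handled as in the birational theory of foliations on surfaces \cite{brunella}. Related arguments for autonomous vector fields with single-valued solutions appear in Guillot and Rebelo \cite{gr} and Guillot \cite{guillot}.

\begin{lemma}\label{shapelem}
Let $I_0$ be a connected component of $I$ which is of fibre type and contains a transversal curve $C_*$. After contracting some $(-1)$-curves in $I_0$, the model is still reduced, and $I_0$ consists of $C_*$ and disjoint chains of rational curves. Each chain meets $C_*$ once, in one of its end curves.
\end{lemma}
\begin{proof}
Call a tangential rational curve a \emph{tip} if $\kappa=1$, and a \emph{link} if $\kappa=2$. Let $C_1$ be a tip, or a link which meets a transversal curve. In the first case its \emph{exit} is its only zero, and in the second case it is the other zero. If the exit of $C_i$ is a corner, let $C_{i+1}$ be the other curve through it. If $C_{i+1}$ is a link, its exit is its other zero, and we continue.

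Let $d_i$ be the determinant of minus the intersection matrix of $C_1,\dots,C_i$, with $d_0=1$ and $d_{-1}=0$. Then $d_i>0$, because these curves form a proper subconfiguration, and $d_i=-C_i^2\,d_{i-1}-d_{i-2}$. By Lemma \ref{formlem} iii), iv) and induction,
\begin{equation}
\text{the exit of $C_i$ is a simple zero of index }-d_i/d_{i-1}\ne0.
\label{exit}
\end{equation}
In particular, if the exit is a corner, then $C_{i+1}$ is tangential and has a simple zero there.

A maximal chain $C_1,\dots,C_l$ of this kind which starts with a tip will be called a \emph{twig}. Since $I_0$ contains $C_*$, the exit of $C_l$ is a corner, and $C_{l+1}$ is neither a tip nor a link. So $C_{l+1}$ has $2g+\kappa\ge3$, and we say that it \emph{carries} the twig. Distinct twigs are disjoint, and no twig meets a transversal curve.

If a twig contains a $(-1)$-curve $E$, we contract it. We check that the model stays reduced. If $E$ is a link, then $D\cdot E=0$ gives $\delta(E)=\delta+\delta_1$ in the notation of (\ref{corner}) at the new corner. If $\alpha$ and $\beta$ both vanished there, $\delta(E)$ would be smaller. If $E$ is a tip, then $D\cdot E=-1$ gives $\delta(E)=\delta+1$ in the notation of (\ref{smooth}), which forces $a_0\ne0$. After finitely many contractions, all curves in twigs have self-intersection at most $-2$. Then $d_l\ge2$ for every twig.

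On a twig, the equations $F\cdot C_i=0$ give $n_{C_{l+1}}=d_l\,n_{C_1}$. By Lemma \ref{formlem}, $D$ has degree $-1$ on tips and degree $0$ on links and transversal curves. Hence
\begin{equation}
0=F\cdot D=\sum_Cn_C\Bigl(2g(C)-2+\kappa(C)-\sum\frac1{d_l}\Bigr).
\label{count}
\end{equation}
The outer sum is over the tangential curves of $I_0$ which are not in twigs, and the inner sum is over the $s$ twigs carried by $C$. If $s=0$, the bracket is non-negative, as $\kappa\ge1$ and $C$ is not a tip. If $s=1$, it is at least $1/2$. If $s\ge2$, then $C$ has a further corner, since $I_0$ contains $C_*$. So $\kappa\ge s+1$, and the bracket is at least $s/2-1\ge0$. All brackets in (\ref{count}) therefore vanish. Thus every tangential curve outside the twigs is a link or a \emph{fork}, that is, a rational curve with $\kappa=3$ which carries two twigs.

Now start at a corner of $C_*$ and follow the links. By (\ref{exit}), we never enter a transversal curve. We never enter a twig either, since twigs are not carried by links. So we stop either at a link whose exit is a base point, or on entering a fork.

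Suppose that we enter a fork. The links which we have passed, the fork and its two twigs form a tree $T$. At a corner between two curves of $T$, the two indices are nonzero and inverse to each other. The only other zero on $T$ is the corner with $C_*$, and it has index $0$. As $T$ is a tree, we can choose $r_C\in\K^*$ for $C\subset T$ such that $r_{C_1}=-\lambda\,r_C$ whenever $C$ has index $\lambda$ at its corner with $C_1\subset T$. By Lemma \ref{formlem} iii), the vector $(r_C)$ lies in the kernel of the intersection matrix of $T$. This is impossible, because $T$ is negative definite.

Hence each corner of $C_*$ starts a chain of links which ends at a base point. As $I_0$ is connected, it contains no other curves.
\end{proof}

\begin{lemma}\label{fiblem}
In the situation of Lemma \ref{shapelem}, there is a fibration $\varphi:X\to\Gamma$ over a curve such that $I$ is contained in fibres, and a multiple of $F$ is a union of fibres.
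\end{lemma}
\begin{proof}
Contract the chains. We obtain a normal projective surface $\bar X$ \cite{artin}, on which the image $\bar C$ of $C_*$ has $\bar C^2=0$. At each point of $\bar C$, the pair $(\bar X,\bar C)$ is formally the quotient of $({\mathbb A}^2,\{y=0\})$ by a finite cyclic group, possibly trivial, which acts freely outside the origin \cite[Th.~4.15]{km}.

The quotient map is \'etale outside the origin, so that $\partial$ lifts to this chart. With $\delta=\delta(C_*)$, transversality gives
\[
\partial x=y^{1-\delta}\,\tilde a,\qquad\partial y=y^{1-\delta}\,b,\qquad\tilde a,\ b\in\K[[x,y]].
\]
As in Lemma \ref{formlem} i), the leading terms of $\partial y/y$ form a nonzero section of the orbifold line bundle $\cO(\delta\bar C)|_{\bar C}$. This bundle has degree $\delta\,\bar C^2=0$. Therefore $b$ is a unit in every chart.

For $n\ge1$ we have
\[
\partial(\phi(x)\,y^n)=n\,b(x,0)\,\phi(x)\,y^{n-\delta}+O(y^{n-\delta+1}).
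\]
It follows that the equation $\partial t=1$ has a unique formal solution $t$ which vanishes on $y=0$, and that $t$ is $y^\delta$ times a unit. (It measures the time which has elapsed since $\bar C$ was crossed.) The same recursion applies in the completion along $\bar C$ at its generic point. By uniqueness, $t$ is invariant under the cyclic groups, and the local solutions agree.

The polar parts of $t^{-1},t^{-2},\dots$ are thus linearly independent global sections of $\bigcup_n\cO(n\bar C)/\cO$. As $H^1(\bar X,\cO)$ is finite-dimensional, a nontrivial combination of them is the polar part of a rational function. This function is not constant, and its polar divisor $Z$ on $X$ is supported in $I_0$. Since $Z$ moves in a pencil without fixed components, $Z^2\ge0$. Hence $Z^2=0$, $Z$ is a multiple of $F$, and the pencil has no base locus. Let $\varphi$ be its Stein factorization. The other components of $I$ are disjoint from $Z$, and so they lie in fibres.
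\end{proof}

We also need a classical theorem of Poincar\'e on equations of order one; see \cite{matsuda,buium86}. Consider a smooth projective curve of genus at least two over an algebraically closed differential field of characteristic zero, and an extension of the derivation which preserves all the local rings. The theorem states that the function field of the curve is then generated over the base field by elements with zero derivative.

\begin{theorem}\label{odethm}
A system on a surface of general type has no escaping family of solutions.
\end{theorem}
\begin{proof}
Suppose that it has one, and take a reduced model. By Corollary \ref{semicor} and Lemma \ref{deflem}, $I$ has a connected component of fibre type. By Lemma \ref{tanlem}, this component contains a transversal curve. Let $\varphi:X\to\Gamma$ be the fibration of Lemma \ref{fiblem}. Its generic fibre has genus at least two, because $X$ is of general type. By Lemma \ref{zerolem}, $\tau$ vanishes on its fibres.

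If $g\in\K(\Gamma)$, then $\partial g$ has poles only in fibres, and so $\partial g\in\K(\Gamma)$. As $I$ is contained in fibres, $\partial$ preserves the local rings of the generic fibre. Poincar\'e's theorem provides an element with zero derivative which is algebraic over $\K(X)$ and transcendental over $\K(\Gamma)$. The coefficients of its minimal polynomial over $\K(X)$ have zero derivative, and they cannot all lie in $\K(\Gamma)$. So there is a function $g\in\K(X)$, not constant on the generic fibre, with $\partial g=0$.

For almost all $P$, the value $g(P)$ has zero derivative. It therefore lies in $k$ and has height zero. On a model where $g$ is a morphism to $\Proj^1$, the class $\tau$ then vanishes on the fibres of both $g$ and $\varphi$. The sum of two such fibres is big, because $(\varphi,g)$ is generically finite. This contradicts the positivity of $\tau$ on big divisors.
\end{proof}

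\section{The height inequality}
\label{finalsec}
We now combine \S\ref{eqsec} and \S\ref{semisec}.

\begin{theorem}\label{mainthm}
Let $X$ be a smooth projective surface of general type over $K_0$, with $c_1^2>2c_2$. Then there are a constant $c$ and a finite union $Z\subset X_\K$ of curves of geometric genus at most one, such that
\[
h(P)\le c\,(d(P)+1)\qquad\text{for all }P\in X(\K)\setminus Z.
\]
\end{theorem}
\begin{proof}
Contracting a $(-1)$-curve increases $c_1^2-2c_2$, so that the minimal model of $X$ satisfies the hypothesis. By Corollary \ref{odecor} and Theorem \ref{odethm}, this model has no escaping family, and hence neither has $X$. The inequality therefore holds outside a proper closed subset.

On the normalization of a curve of genus at least two in this subset, the canonical class is ample. Its height is at most $(2+\epsilon)\,d(P)+O(1)$, by Vojta's theorem \cite{vojta}. After increasing $c$, we can remove these curves and the isolated points from the subset.
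\end{proof}

\begin{corollary}\label{blcor}
Let $X$ be as in Theorem \ref{mainthm}, and suppose that $X_\K$ is not birational to a surface defined over $k$. Then, for every finite extension $K_1$ of $K_0$, the set $X(K_1)$ is not Zariski dense. All but finitely many of its points lie on a finite union of curves, each of which is isotrivial or of geometric genus at most one.
\end{corollary}
\begin{proof}
Write $K_1=k(B_1)$, and extend $X$ to a projective family ${\mathcal X}\to B_1$. On $X(K_1)$ the discriminant is bounded, so that the points outside $Z$ have bounded height. The corresponding sections belong to finitely many irreducible families, parametrized by varieties over $k$.

If $X(K_1)$ were dense, then for one of these varieties $T$ the map $T\times B_1\to{\mathcal X}$ would be dominant. The general closed fibre of ${\mathcal X}$ would then be dominated by $T$. A fixed variety dominates only finitely many birational classes of surfaces of general type \cite{dm,maehara}. So the canonical models of the fibres would define a constant map to their moduli space, contrary to the hypothesis.

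The closure of $X(K_1)$ thus consists of finitely many points and curves. By the theorem of Manin and Grauert, those curves in it which have genus at least two are isotrivial.
\end{proof}

\begin{remark}\label{scoperem}
The Chern numbers enter only through Lemma \ref{biglem}. By (\ref{xi3}), both results hold for every minimal surface of general type with $c_1^2>c_2$ such that $M\cdot K_X<m\,(c_1^2-c_2)$ for all nonzero maps $M\to S^m\Omega$, $m\ge1$. Without this condition, our argument for $c_2<c_1^2\le2c_2$ yields only one differential equation for the two coordinates of a point, and we do not settle that range. Theorem \ref{odethm}, on the other hand, holds for every surface of general type.
\end{remark}

\appendix
\section{The construction of a reduced model}
\label{app}
We prove Lemma \ref{reslem}. It is a time-dependent analogue of Seidenberg's theorem \cite{seidenberg}. It needs its own proof, because the centres of the blow-ups move with $z$, and so there is no fixed foliation on the surface to be resolved.

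By blowing up points of $I$ and of its total transforms, we first arrange that $I$ has simple normal crossings. At a smooth point of $I$, with the notation of (\ref{smooth}), define the \emph{order}
\[
\mu=\min\{\ord_xa(x,0),\ 1+\ord_xb(x,0)\}.
\]
A change of coordinates multiplies $a(x,0)$ by a unit, and replaces $b(x,0)$ by a unit multiple of $b(x,0)+\phi(x)\,a(x,0)$ with $\phi$ regular. So $\mu$ is well defined. It vanishes at all but finitely many points. A point has order $0$ if $a_0\ne0$, and it has order $1$ if $a_0=0$ and $(a_1,b_0)\ne(0,0)$.

\subsection{Monomial blow-ups}
Let $p\in I$, and choose coordinates at $p$ with $I\subset\{xy=0\}$. Let ${\mathcal N}$ be the Newton polygon of the three Laurent series $1$, $\partial x/x$ and $\partial y/y$. This is the convex hull of the sets $(i,j)+{\mathbb R}_{\ge0}^2$, for the monomials $x^iy^j$ which occur in them.

Blow up $p$, and then crossing points of the total transform of $xy=0$. Each exceptional curve $E$ corresponds to a pair $(s,t)$ of coprime positive integers, the orders of $x$ and $y$ along $E$. Continue until every compact side of ${\mathcal N}$ is normal to one of these pairs. In a chart with monomial coordinates $x_1,y_1$, the series $\partial x_1/x_1$ and $\partial y_1/y_1$ are obtained from $\partial x/x$ and $\partial y/y$ by a unimodular integer matrix. Hence
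\begin{equation}
\delta(E)=-\min_{\mathcal N}\,(si+tj),
\label{deltaE}
\end{equation}
and at each crossing point the three series generate a principal ideal. This means that, at such a point,
\[
\partial x_1/x_1=x_1^{-\delta_1}y_1^{-\delta_2}\alpha,\qquad\partial y_1/y_1=x_1^{-\delta_1}y_1^{-\delta_2}\beta,
\]
where $\delta_1,\delta_2$ are the values of $\delta$ on the two curves, and where $\alpha$, $\beta$ and $x_1^{\delta_1}y_1^{\delta_2}$ generate the unit ideal.

If both curves lie in $I$, the corner therefore satisfies condition i) of the definition. Suppose that only $y_1=0$ lies in $I$. Then $\delta_1\le1$, and in (\ref{smooth}) we have $a=x_1^{1-\delta_1}\alpha$ and $b=x_1^{-\delta_1}\beta$. If $\delta_1=1$, then $\beta(0)=0$ because $b$ is regular, so that $\alpha(0)\ne0$ and $\mu=0$. If $\delta_1=0$, then $\mu=1$.

We apply this construction at every corner of $I$. All corners then satisfy condition i), and the later steps preserve this.

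\subsection{Points of order at least two}
Apply the same construction at a smooth point $p$ of $I$ with $\mu\ge2$, where $I=\{y=0\}$ has multiplicity $\delta$ in $D$. The lowest vertex of ${\mathcal N}$ is $(\mu-1,-\delta)$. Its compact faces lie in the strip $-1\le i\le\mu-1$, and the exponent $i=-1$ occurs only in $\partial x/x$.

Let $E\subset I$ be an exceptional curve with weights $(s,t)$. Away from its two crossing points, $E$ has the coordinate $w=x^ty^{-s}$. The restrictions of $a$ and $b$ to $E$ are Laurent polynomials in $w$. They are formed from the terms on the face of ${\mathcal N}$ where the minimum in (\ref{deltaE}) is attained. Consecutive lattice points on this face differ by $t$ in the exponent $i$. Let $\mu_1$ be the order of a point of $E$ which is not a crossing point.

If $E$ is tangential, then $a|_E\ne0$, and hence $\mu_1\le\mu/t$. If $E$ is transversal, then the leading terms of $\partial w/w=t\,\partial x/x-s\,\partial y/y$ cancel. So $b|_E$ is a nonzero multiple of the leading part of $\partial y/y$, whose exponents satisfy $0\le i\le\mu-1$. Hence $\mu_1\le1+(\mu-1)/t$.

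In both cases $\mu_1\le\mu$. Equality requires that $t=1$ and that the face contain $(\mu-1,-\delta)$. In that event (\ref{deltaE}) gives $\delta(E)=\delta-s\,(\mu-1)<\delta$. Thus $p$ is replaced by finitely many points of order at least two, at each of which the pair $(\mu,\delta)$ is lexicographically smaller. After finitely many steps, all smooth points of $I$ have order at most one.

\subsection{Points of order one}
Let $p$ be a point of order one on a tangential curve. Write $a=a_1x+a_2y+\cdots$, and blow up $p$ once, with exceptional curve $E$. In the chart $y=xy_1$, at the crossing point with the old curve,
\[
\partial x/x=x^{-\delta}y_1^{-\delta}\,(a_1+\cdots),\qquad\partial y_1/y_1=x^{-\delta}y_1^{-\delta}\,(b_0-a_1+\cdots).
\]
The two constants are not both zero. So $\delta(E)=\delta$, and the crossing point is a corner which satisfies i) if $E\subset I$. In the chart $x=x_1y$, which contains the rest of $E$,
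\begin{equation}
\partial x_1=y^{-\delta}\bigl((a_1-b_0)\,x_1+a_2+O(y)\bigr),\qquad\partial y=y^{1-\delta}\,(b_0+O(y)).
\label{last}
\end{equation}

If $a_1\ne b_0$, then $E$ is tangential and has exactly one zero in this chart. It has order one, and the pair $(a_1,b_0)$ is replaced there by $(a_1-b_0,b_0)$. This proves the second statement of Lemma \ref{reslem}. It also shows that a point with $a_1=n\,b_0$, $n\ge2$, is replaced by one with $a_1=(n-1)\,b_0$.

It remains to consider $a_1=b_0\ne0$. If $a_2\ne0$, then by (\ref{last}) the curve $E$ is tangential and has no zero in the second chart. If $a_2=0$ and $\delta\ge2$, then $E$ is transversal, with $b\ne0$ everywhere. If $a_2=0$ and $\delta=1$, then $E$ does not lie in $I$, and the crossing point has order $0$. In each case the point which violated condition ii) has disappeared. Points of order one on transversal curves satisfy ii) already. This completes the proof of Lemma \ref{reslem}.

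\end{document}
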